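\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\X}{\mathbb X}
\newcommand{\F}{\mathbb F}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\N}{\mathcal N}
\newcommand{\V}{\mathcal V}
\newcommand{\Z}{\mathcal Z}
\newcommand{\I}{\mathcal I}
\newcommand{\Com}{\mathcal C}
\newcommand{\Con}{\mathscr C}
\newcommand{\q}{\mathfrak q}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
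\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Backreaction for the Einstein--Vlasov system]
{Measure propagation and backreaction for the Einstein--Vlasov system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In the approach of Green and Wald to averaging in cosmology, solutions of the
Einstein equations with matter converge uniformly and have bounded first
derivatives. The limit carries an additional trace-free stress tensor, the
backreaction. Their theorem provides no evolution equation for this tensor, nor
for the averaged matter. We study both for collisionless matter, with no
symmetry, no gauge condition and no bound on second derivatives. If the
particles stay away from the speed of light, the backreaction is a massless
Vlasov field, however large the density contrast. In particular the clumping of
matter cannot generate it. If the densities are bounded in $L^q$ for some $q>1$,
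the same holds for all speeds and the averaged matter obeys the Vlasov equation,
so that the Einstein--Vlasov system is closed under these limits. Closure fails
if only the mass is bounded: we construct stacks of thin disks with a smooth
limit metric in which the averaged particles do not follow geodesics.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Cosmological models rest on a smooth metric, although matter is gathered in
structures far denser than the mean. The Einstein equations being nonlinear, an
average of solutions need not be a solution. The discrepancy is called
backreaction. After the work of Isaacson \cite{Isaacson}, Burnett
\cite{Burnett} proposed to study it on sequences of metrics such that
\begin{equation}\label{eq:hf}
 g_n\to g\ \text{locally uniformly},\qquad \p g_n\ \text{is locally bounded},
\end{equation}
and conjectured that limits of vacuum metrics solve the Einstein--massless Vlasov
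system. Green and Wald \cite{GW} introduced matter in this framework. They only
ask for the weak energy condition, and the densities may be unbounded. For a
smooth limit they obtain
\begin{equation}\label{eq:GW}
 G(g)+\Lambda g^{-1}=T+t,
\end{equation}
where $T$ is the weak limit of the stress-energy tensors, and the backreaction
$t$ is trace-free and satisfies the weak energy condition. The relevance of
\eqref{eq:hf} to the actual universe has been debated \cite{Buchert}; we take it
as given. The information on $t$ is algebraic, and the Bianchi identity only says
that the sum $T+t$ is conserved. Matter could thus feed $t$, for instance while
structures form, and the motion of the averaged matter is left undetermined.

Transport equations for $t$ were obtained later for vacuum sequences. Huneau and
Luk treated $U(1)$-symmetric metrics in an elliptic gauge \cite{HL1}, and then
metrics in generalized wave coordinates with a prescribed growth of second
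derivatives \cite{HL2}. Luk and Rodnianski treated angularly regular spacetimes
\cite{LR}. We refer to \cite{HL3,Touati} for surveys, to \cite{LL} for torus
symmetry, and to \cite{MRS} for the stability of the strong energy condition
under uniform convergence. Guerra and Teixeira da Costa \cite{GT} weakened the
assumptions of \cite{HL1}. They also observed that, in the presence of matter,
the transport equation acquires a source term tied to the lack of compactness of
the stress-energy tensors.

This leads to the following question, which to our knowledge has remained open:
for a given matter model, which equations do the two terms on the right of
\eqref{eq:GW} satisfy? We consider collisionless matter, the standard description
of dark matter and of systems of stars or galaxies. We find that matter and
backreaction exchange no energy, even when matter concentrates, provided its
speed stays below that of light. We also find that the equation of motion of the
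particles survives averaging if their density is bounded in some $L^q$, $q>1$,
and that concentration can destroy it.

Our starting point is the method of Burq, Dehman and Le Rousseau \cite{BDLR} for
the control of waves on rough manifolds. They derive the transport equation of a
microlocal defect measure with a single derivative on the metric, by means of the
commutator estimate of Calder\'on \cite{Calderon} and Coifman--Meyer \cite{CM}.
No Hamiltonian flow is needed, and they show that the support of the measure is
nevertheless a union of bicharacteristics. In their work the metrics converge in
the Lipschitz norm. Under \eqref{eq:hf} they do not, and two new terms appear in
the commutator computation. One is the work done by the oscillations of the
metric on the particles. The other is cubic in these oscillations. We prove that
both tend to zero.

Several ingredients come from elsewhere. For the first term we use velocity
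averaging \cite{GLPS,DL}, and in particular the absence of resonance between
waves and subluminal particles, as in \cite{BGP}. The second term is a matter of
trilinear compensated compactness \cite{JMR,HL1}. The defect measure we use is a
gauge-free form of that of \cite{HL2}. The separation of almost collinear
frequencies is found in \cite{IP,HL2}, and the roles of the Lagrangian structure
and of parity are pointed out in \cite{GT}.

\subsection{Outline}
The setting and the results are given in Sections~\ref{sec:setting}
and~\ref{sec:results}. Section~\ref{sec:tools} contains the algebra of the
Einstein operator and the multilinear estimates. In Section~\ref{sec:defect} we
construct the defect measures and obtain the limit Einstein equation.
Section~\ref{sec:matter} is devoted to the interaction with matter and to the
closure theorem. The transport of the backreaction is proven in
Section~\ref{sec:transport}, and the thin disks are constructed in
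Section~\ref{sec:disks}.

\subsection{Setting}\label{sec:setting}
Let $\M$ be a smooth manifold of dimension $d\geq3$ and let $\Lambda\in\R$.
Metrics are locally Lipschitz, of signature $(-,+,\dots,+)$. Their Einstein tensor
$G(g)$ is a distribution \cite{GeTr}; see \eqref{eq:weak}. We write
$\la\cdot,\cdot\ra$ for the scalar product that $g$ induces on tensors,
$\xi^\sharp$ for the vector associated with a covector $\xi$, and
\[
 p(x,\xi)=\la\xi,\xi\ra,\qquad H_pa=\p_\xi p\cdot\p_xa-\p_xp\cdot\p_\xi a .
\]
A \emph{kinetic measure} is a nonnegative linear form on the continuous functions
on $T^*\M\setminus0$ that are positively homogeneous of degree two and compactly
supported in $x$. In a chart $U$ it is a Radon measure on $U\times\Sp$, with
$\Sp$ the Euclidean unit sphere. Its projection on $U$ is called its
\emph{density}. The stress-energy tensor of a kinetic measure $f$ acts on
symmetric tensor fields $\phi$ by
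$T_g(f)(\phi)=\int\phi(\xi^\sharp,\xi^\sharp)\,df$.

\begin{definition}[Einstein--Vlasov system]\label{def:EV}
A kinetic measure $f$ solves the Vlasov equation for $g$ if
$\supp f\subset\{p\leq0\}$ and
\begin{equation}\label{eq:vlasov}
 \int H_pa\,df=0
\end{equation}
for every smooth $a$, positively homogeneous of degree one and compactly
supported in $x$. The pair $(g,f)$ solves the Einstein--Vlasov system if moreover
$(G(g)+\Lambda g^{-1})\,d\mathrm{vol}_g=T_g(f)$.
\end{definition}

In \eqref{eq:vlasov}, $\p g(x)$ is the limit of the averages of $\p g$ over balls
shrinking to $x$, and this limit is required to exist $f$-almost everywhere in
each chart. The requirement is automatic if $g$ is $\Con^1$, or if the density of
$f$ is a function. A classical solution of the Vlasov equation gives such an $f$
by integration over the mass shell. Mixtures of species, massless particles and
dust are included. For massless particles this is the radially averaged
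formulation of \cite{HL1,HL2}.

\subsection{Main results}\label{sec:results}
Throughout, $(g_n,f_n)$ is a sequence of solutions of the Einstein--Vlasov system
that satisfies \eqref{eq:hf}, with $g$ Lorentzian. The following form of
\eqref{eq:GW} fixes the notation.

\begin{proposition}[limit Einstein equation]\label{prop:limit}
Along a subsequence, $f_n$ converges weakly to a kinetic measure $f$, and
\[
 (G(g)+\Lambda g^{-1})\,d\mathrm{vol}_g=T_g(f)+T_g(\mu).
\]
Here $\mu$ is a kinetic measure supported in $\{p=0\}$, with locally bounded
density. It is given by \eqref{eq:mu} in terms of the microlocal defect measure
of $g_n-g$.
\end{proposition}

We fix such a subsequence and consider two assumptions.
\begin{itemize}
\item[(H1)] \emph{Bounded speeds.} For some $n_0$, the closure of
$\bigcup_{n\geq n_0}\supp f_n$ in the cosphere bundle lies in $\{p<0\}$.
\item[(H2)] \emph{No concentration.} The densities of the $f_n$ are bounded in
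$L^q_{\rm loc}$ for some $q>1$.
\end{itemize}
Assumption (H1) says nothing about the densities, and (H2) says nothing about the
speeds.

\subsubsection{Propagation of the backreaction}

\begin{theorem}[transport of the backreaction]\label{th:transport}
Under {\rm(H1)} or {\rm(H2)}, the measure $\mu$ solves the Vlasov equation for $g$.
\end{theorem}

If $f_n=0$ this is the statement conjectured by Burnett. The proof has to cover
that case along the way, but our concern is with $f_n\neq0$, and the content of
the theorem is that matter produces no source term.

For a $\Con^1$ metric, null geodesics are the projections of the integral curves
of $H_p$ in $\{p=0,\ \xi\neq0\}$. They exist but need not be unique.

\begin{corollary}[matter does not generate backreaction]\label{cor:nogen}
Assume {\rm(H1)} or {\rm(H2)}.
\begin{enumerate}
\item Let $g$ be $\Con^1$, and let $\mathcal O$ be an open set met by every
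maximal null geodesic. If $T_g(\mu)=0$ in $\mathcal O$, then $\mu=0$ on $\M$.
\item If $g$ is $\Con^2$, then $T_g(f)$ is divergence free.
\end{enumerate}
\end{corollary}

The condition on $\mathcal O$ is a geometric control condition. It holds for a
neighborhood of a Cauchy hypersurface in a smooth globally hyperbolic spacetime.
Thus, if backreaction is absent initially, it is absent at all times, whatever
structures the matter forms within \eqref{eq:hf} and (H1).

\subsubsection{Motion of the averaged matter}

\begin{theorem}[closure]\label{th:closure}
Under {\rm(H2)}, the measure $f$ solves the Vlasov equation for $g$. Consequently
$(g,f+\mu)$ solves the Einstein--Vlasov system, with a density in $L^q_{\rm loc}$.
\end{theorem}

The mass of $f_n$ is always locally bounded. This bound, which is the case $q=1$
for measures, does not suffice.

\begin{theorem}[lack of closure]\label{th:disks}
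For $d=4$ and $\Lambda=0$ there is a sequence of static solutions $(g_n,f_n)$,
satisfying \eqref{eq:hf} and {\rm(H1)}, with the following properties.
\begin{enumerate}
\item The limit $g$ is smooth, $g_n\to g$ in $W^{1,r}_{\rm loc}$ for all
$r<\infty$, and $\mu=0$.
\item No weak limit point of $(f_n)$ solves the Vlasov equation for $g$.
\end{enumerate}
\end{theorem}

\begin{remark}
In this example the particles form thin disks, and the $g_n$ are Lipschitz and
piecewise smooth. The density is concentrated on narrow rings. The gravity of a
ring holds together particles of different orbital speeds, and this force is not
recorded by the limit metric. The theorem concerns the limit of the actual
particles. It does not say that $g$ cannot be supported by another Vlasov field.
\end{remark}

\subsubsection{Some open questions}
We leave the following points undecided.
\begin{enumerate}
\item Does Theorem~\ref{th:transport} hold with neither (H1) nor (H2)?
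\item Does Theorem~\ref{th:closure} hold for equi-integrable densities?
\item Can the metrics $g_n$ in Theorem~\ref{th:disks} be chosen smooth?
\end{enumerate}

\section{Geometric aspects and operators}\label{sec:tools}

\subsection{The Einstein operator and its symbols}
Let $\Sym$ be the space of symmetric bilinear forms on $\R^d$. In coordinates,
Einstein's first order Lagrangian can be written
\[
 -2|g|^{1/2}g^{ij}\big(\Gamma^k_{il}\Gamma^l_{jk}-\Gamma^k_{ij}\Gamma^l_{kl}\big)
 =\tfrac12M(g)\p g\cdot\p g,
\]
where $|g|=|\det g|$ and $M(g)$ is a symmetric matrix on $\R^d\otimes\Sym$ that
depends smoothly on the Lorentzian matrix $g$. Its first variation is
\begin{equation}\label{eq:weak}
 \E(g,\phi):=\int\Big(M(g)\p g\cdot\p\phi+\tfrac12M'(g)[\phi]\,\p g\cdot\p g\Big)dx
 =2\int G^{ij}\phi_{ij}\,|g|^{1/2}dx .
\end{equation}
This defines $G(g)$ for a Lipschitz metric.

Fix a Lorentzian matrix $g$ and $\xi\neq0$. For $h,h'\in\Sym$ and a covector $X$, set
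\begin{gather*}
 \q(h,h')=\la h,h'\ra-\tfrac12\tr h\,\tr h',\qquad
 Bh=h(\xi^\sharp,\cdot)-\tfrac12(\tr h)\,\xi,\\
 KX=\xi\otimes X+X\otimes\xi,\qquad R=p-KB .
\end{gather*}
The form $\q$ is nondegenerate since $d\geq3$. One has $BK=p$ and
$\q(KX,h)=2\la X,Bh\ra$. The symbol of the linearized Ricci tensor is $R/2$.
Linearizing \eqref{eq:weak} at $g$ thus gives
\begin{equation}\label{eq:E}
\begin{split}
 E(\xi)(h,h')&:=M(g)(\xi\otimes h)\cdot(\xi\otimes h')=|g|^{1/2}\q(Rh,h')\\
 &\phantom{:}=|g|^{1/2}\big(p\,\q(h,h')-2\la Bh,Bh'\ra\big).
\end{split}
\end{equation}
The map $K$ is injective. Let $K^+$ be its Euclidean left inverse, and set
\[
 \Pi=1-KK^+,\qquad Q(h,h')=|g|^{1/2}\q(\Pi h,\Pi h').
\]
The projection $\Pi$ removes the infinitesimal changes of coordinates. Both $R$
and $Q$ are even in $\xi$. For $\xi_1+\xi_2+\xi_3=0$ we also set
\[
 V(h_1,h_2,h_3)=\sum_{\rm cyclic}M'(g)[h_1](\xi_2\otimes h_2)\cdot(\xi_3\otimes h_3).
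\]
We say that two multilinear symbols are \emph{congruent}, and write $\equiv$, if
their difference is a sum of terms with smooth coefficients, in each of which one
argument appears through $R$, taken at the frequency of that argument. The second
item below says that, modulo $K$, the symbol $E$ is of real principal type in the
sense of Dencker \cite{Dencker}.

\begin{lemma}\label{lem:alg}
\begin{enumerate}
\item One has $p\Pi=\Pi R$ and $B\Pi=-K^+R$.
\item One has $pQ\equiv0$, and $\delta E\equiv(\delta p)Q$ for any first order
derivative $\delta$ with respect to $(g,\xi)$.
\item Let $h$ be complex with $Rh=0$. If $p\neq0$ then $Q(h,\bar h)=0$. If $p=0$
then $Q(h,\bar h)=|g|^{1/2}\q(h,\bar h)\geq0$.
\item Near a triple of nonzero frequencies with $p(\xi_j)\neq0$ for some $j$, one
has $V\equiv0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $RK=0$, one has $R=R\Pi=p\Pi-KB\Pi$. Applying $\Pi$ and $K^+$ gives (1), and
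$pQ\equiv0$ follows. Next,
\[
 E(h,h')=E(\Pi h,\Pi h')=pQ(h,h')-2|g|^{1/2}\la B\Pi h,B\Pi h'\ra .
\]
Apply $\delta$. Apart from $(\delta p)Q$, every term contains $p\Pi$ or $B\Pi$,
undifferentiated, acting on $h$ or on $h'$. This proves (2).

If $Rh=0$ and $p\neq0$, then $\Pi h=0$ by (1). If $p=0$, then $Bh=B\Pi h=0$, and
so $\q(\Pi h,\Pi\bar h)=\q(h,\bar h)$. Take a null frame $L=\xi^\sharp$,
$\underline L$, $e_1,\dots,e_{d-2}$ with $\la L,\underline L\ra=-1$. The equation
$Bh=0$ reads $h(L,L)=h(L,e_i)=0$ and $h(L,\underline L)=-\frac12\tr h$. Hence
$\q(h,\bar h)=\sum_{i,j}|h(e_i,e_j)|^2$, which is (3).

For (4) we use the Bianchi identity $\E(\tilde g,\mathscr L_Y\tilde g)=0$, valid
for smooth $\tilde g$ and compactly supported vector fields $Y$. Take
$\tilde g=g+s_2k_2+s_3k_3$ and apply $\p_{s_2}\p_{s_3}$ at $0$. The result is
bilinear in $(k_2,k_3)$, so we may choose $k_j=e^{ix\cdot\xi_j}h_j$. Let
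$Y=\chi X^\sharp$ with $\chi\in\Con_c^\infty$. Integration by parts replaces
$\p\chi$ by $i\xi_1\chi$, and one finds
\[
 V(K(\xi_1)X,h_2,h_3)=E(\xi_2)(h_2,\ell_3)+E(\xi_3)(h_3,\ell_2),
\]
with $\ell_j=\la X,\xi_j\ra h_j+K(\xi_1)\big(h_j(X^\sharp,\cdot)\big)$. If
$p(\xi_1)\neq0$, write $h_1=p^{-1}(Rh_1+KBh_1)$ at the frequency $\xi_1$ to get
$V\equiv0$. The other cases follow by symmetry.
\end{proof}

\subsection{Trilinear forms}\label{sec:tri}
We write $D=-i\p$ and $\hat\xi=\xi/|\xi|$. A function $b\in\Con^\infty(\Sp)$ is
extended with degree zero. For $1<r<\infty$, the norm of $b(D)$ on $L^r(\R^d)$ is
at most $C_r\|b\|_{\Con^N}$. Here and below $N$ is a large integer that depends
only on $d$. Fix $\psi\in\Con_c^\infty(-\frac14,\frac14)$ equal to $1$ near $0$.
Set $\varphi(s)=\psi(s)-\psi(2s)$ and $P_k=\varphi(2^{-k}|D|)$.

A sequence is called \emph{oscillating} if, for every $1<r<\infty$, it is bounded
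in $L^r(\R^d)$ and tends to $0$ in $W^{-1,r}(\R^d)$. This class is stable under
the operators $b(D)$. By uniform approximation, it is also stable under
multiplication by continuous functions that are constant outside a compact set.
If $y_n$ is oscillating, then $\psi(\eps|D|)y_n\to0$ in $L^r$ for each $\eps>0$.
In identities between functions, $o(1)$ denotes a sequence that tends to $0$ in
all these spaces $L^r$.

Consider the triples of nonzero frequencies with $\xi_1+\xi_2+\xi_3=0$, modulo
positive dilations. Where $\xi_1$ is small we use the coordinates
\begin{equation}\label{eq:coord}
 \xi_1=s\omega,\quad\xi_2=\theta,\quad\xi_3=-\theta-s\omega,\qquad
 0<s<1/4,\quad\omega,\theta\in\Sp,
\end{equation}
and we add the face $\F_1=\{s=0\}\simeq\Sp\times\Sp$. Adding $\F_2$ and $\F_3$ in
the same way gives a compact manifold $\X$ with boundary. The maps $\hat\xi_j$ are
smooth on $\X$. Permutations of the indices and invertible linear maps of $\R^d$
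act on $\X$ by diffeomorphisms. We denote by $\Z\subset\X$ the \emph{collinear
set}, where the $\hat\xi_j$ coincide up to sign.

For $m\in\Con^\infty(\X)$, with values in trilinear forms on finite dimensional
spaces, set
\[
 I_m(y_1,y_2,y_3)=(2\pi)^{-2d}\int_{\xi_1+\xi_2+\xi_3=0}
 m(\xi)\big(\widehat{y_1}(\xi_1),\widehat{y_2}(\xi_2),\widehat{y_3}(\xi_3)\big)
 \,d\xi_1d\xi_2 .
\]
Let $\|m\|_*$ be the norm of $I_m$ on $L^3\times L^3\times L^3$. It is unchanged if
the frequencies are composed with an invertible linear map. We rely on the
following result \cite{CM}.

\begin{theorem}[Coifman--Meyer]\label{th:CM}
If $\sigma(\xi_1,\xi_2)$ is smooth on $\R^{2d}\setminus0$ and positively
homogeneous of degree zero, then $\|\sigma\|_*$ is bounded by a constant times the
$\Con^N$-norm of $\sigma$ on the unit sphere.
\end{theorem}

We also need angular cutoffs. For small $\delta>0$, let $e$ range over a maximal
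$\delta$-separated set in $\Sp/\{\pm1\}$. This set has $O(\delta^{1-d})$ elements.
Let $(\kappa_e)$ be a smooth even partition of unity on $\Sp$, with $\kappa_e\geq0$
supported within $2\delta$ of $\pm e$. Let $\tilde\kappa_e$ be even, equal to $1$
within $3\delta$ of $\pm e$, and supported within $4\delta$. Derivatives of order
$j$ of these functions are taken to be $O(\delta^{-j})$. Let $L_e$ be the identity
on $\R e$ and the multiplication by $\delta$ on $e^\perp$. Then $\kappa_e\circ L_e$
and $\tilde\kappa_e\circ L_e$ are bounded in $\Con^\infty(\Sp)$, and are supported
in a cone $\{|\xi|\leq C|\xi\cdot e|\}$.

\begin{proposition}\label{prop:tri}
Let $m\in\Con^\infty(\X)$.
\begin{enumerate}
\item One has $\|m\|_*\leq C\|m\|_{\Con^N}$.
\item If $m=0$ on $\p\X$, then $m$ is the limit in $\|\cdot\|_*$ of symbols
$\kappa m$, with $\kappa$ smooth, scalar and compactly supported in the interior
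of $\X$.
\item There are smooth functions $\kappa^\delta$ on $\X$, invariant under
permutations and equal to $1$ near $\Z$, such that
$\|\kappa^\delta m\|_*=O(\delta^{1/2})$ whenever $m=0$ on $\Z$.
\item Let $y_n,z_n,z_n'$ be oscillating, and let $\chi$ be continuous and constant
outside a compact set. Then $[\chi,b(D)]y_n=o(1)$. Moreover
$I_m(\chi y_n,z_n,z_n')$, $I_m(y_n,\chi z_n,z_n')$ and $I_m(y_n,z_n,\chi z_n')$
differ by sequences that tend to $0$.
\end{enumerate}
\end{proposition}

\begin{proof}
A symbol supported in the interior of $\X$ is covered by Theorem~\ref{th:CM}. For
(1) it is thus enough to consider, in the coordinates \eqref{eq:coord},
\[
 \psi(s)m=\psi(s)m(0,\omega,\theta)+\sum_{j\geq0}m_j,\qquad
 m_j=\varphi(2^js)\big(m-m(0,\omega,\theta)\big).
\]
Expand the first term in spherical harmonics in $\omega$. One obtains a rapidly
convergent series of symbols $b(\hat\xi_1)\sigma$, with $\sigma$ as in
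Theorem~\ref{th:CM}. Next, set $m_{jk}=m_j\varphi(2^{-k}|\xi_2|)$ for
$k\in\mathbb Z$. The function $m_{jk}(2^{k-j}\eta_1,2^k\eta_2)$ is supported where
$|\eta_1|\simeq|\eta_2|\simeq1$, and it is $O(2^{-j}\|m\|_{\Con^N})$ in
$\Con^{2d+1}$. The same bound follows for the $L^1$-norm of the kernel of $m_{jk}$.
Since $|\xi_3|\simeq|\xi_2|$ on the support,
\[
 |I_{m_{jk}}(y_1,y_2,y_3)|\leq C2^{-j}\|m\|_{\Con^N}
 \|\tilde P_{k-j}y_1\|_3\|\tilde P_ky_2\|_3\|\tilde P_ky_3\|_3,
\]
with $\tilde P_k$ enlarged dyadic projections. Interpolation between $L^2$ and
$L^\infty$ gives $\sum_k\|\tilde P_ky\|_3^3\leq C\|y\|_3^3$. Hence
$\|m_j\|_*\leq C2^{-j}\|m\|_{\Con^N}$. This proves (1). It also proves (2), since
$\psi(2^ls)m=\sum_{j\geq l}m_j$ if $m$ vanishes on $\F_1$.

For (3), let $\kappa^\delta$ be the average over permutations of
$\sum_e\kappa_e(\hat\xi_1)\tilde\kappa_e(\hat\xi_2)\tilde\kappa_e(\hat\xi_3)$. It
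suffices to estimate $\sum_em_e$, where
$m_e=\kappa_e(\hat\xi_1)\tilde\kappa_e(\hat\xi_2)\tilde\kappa_e(\hat\xi_3)m$.
Consider the part of $\X$ where the three directions lie in a cone
$\{|\xi|\leq C|\xi\cdot e|\}$. There $L_e$ acts by
\[
 \hat\xi_j\mapsto L_e\hat\xi_j/|L_e\hat\xi_j|,\qquad
 s\mapsto s|L_e\omega|/|L_e\theta| .
\]
This action is smooth in $\delta$ down to $\delta=0$, where it takes its values in
$\Z$. Thus $m_e\circ L_e=O(\delta)$ in $\Con^N(\X)$, and (1) gives
$\|m_e\|_*\leq C\delta$. Let $\kappa_e'$ be a cutoff of the same type, equal to $1$
on $\supp\tilde\kappa_e$. The map $y\mapsto(\kappa_e'(D)y)_e$ is bounded from $L^2$
to $\ell^2(L^2)$. After rescaling by $L_e$, each $\kappa_e'(D)$ is seen to be
bounded on $L^r$ uniformly, so this map has norm $O(\delta^{(1-d)/r})$ from $L^r$ to
$\ell^r(L^r)$. Interpolation with $r=6d$ gives
$\sum_e\|\kappa_e'(D)y\|_3^3\leq C\delta^{-1/2}\|y\|_3^3$. We insert
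$\kappa_e'(D)$ in the three arguments of $I_{m_e}$ and sum with H\"older's
inequality. This yields (3).

In (4) we may assume that $\chi$ is smooth. The operator $b(D)P_k$ has a Schwartz
kernel at scale $2^{-k}$, so its commutator with $\chi$ has norm $O(2^{-k})$. The
sum over $k>l$ is $O(2^{-l})$. The remaining operator $b(D)\psi(2^{-l}|D|)$ sends
oscillating sequences to $o(1)$. This gives the first claim. By the proof of (1),
$m$ is a limit in $\|\cdot\|_*$ of finite sums of symbols $b(\hat\xi_j)\sigma$. By
the first claim we may then take $m=\sigma$. Decompose $\sigma$ dyadically in
$|(\xi_1,\xi_2)|$. The piece at frequency $2^k$ has a Schwartz kernel at scale
$2^{-k}$, and moving $\chi$ from one argument to another costs $O(2^{-k})$. The
part $\sigma\psi(2^{-l}|(\xi_1,\xi_2)|)$ defines a bounded form that only involves
bounded frequencies, so its contribution tends to $0$. We conclude as before.
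\end{proof}

\subsection{Commutators with a low regularity}
Let $a$ be smooth on $\R^d\setminus0$, real, odd and positively homogeneous of
degree one. The operator $A=ia(D)$ is real and antisymmetric, and
$A=\sum_jb_j(D)\p_j$ with $b_j=a\xi_j/|\xi|^2$. For a compactly supported symmetric
matrix $W$, set
\[
 \Com(W;y,z)=\int[W,A]y\cdot z=\int(WAy\cdot z+Wy\cdot Az).
\]
This is the form $I_m(|D|W,y,z)$ with the symbol $m=i(a(\xi_2)+a(\xi_3))/|\xi_1|$,
which is smooth on $\X$ because $a$ is odd. Proposition~\ref{prop:tri} thus
contains Calder\'on's estimate
\begin{equation}\label{eq:calderon}
 |\Com(W;y,z)|\leq C\|\p W\|_3\|y\|_3\|z\|_3,
\end{equation}
and we extend $\Com$ by continuity. The first item of the next lemma is a form of
the commutator expansion in \cite[Section~3.3]{BDLR}.

\begin{lemma}\label{lem:com}
Let $y_n,z_n$ be oscillating.
\begin{enumerate}
\item If $W\in W^{1,3}$, then
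$\Com(W;y_n,z_n)+\sum_j\int(\p_jW)(\p_{\xi_j}a)(D)y_n\cdot z_n\to0$.
\item If $y\in L^3$, $W_n=o(1)$ and $\p W_n$ is oscillating, then
$\Com(W_n;y,z_n)+\int(AW_n)y\cdot z_n\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:calderon} we may take $W$ and $y$ in $\Con_c^\infty$. In (1), bounded
frequencies do not contribute, and at high frequency the symbolic calculus leaves
a remainder of order $-1$. In (2), one has
$\Com(W_n;y,z_n)=\int W_nAy\cdot z_n-\int A(W_ny)\cdot z_n$. The first integral
tends to $0$, and $[A,y]$ is bounded on $L^r$.
\end{proof}

We now test the Einstein equations against $wAu$. Let $u$ be a Lipschitz
Lorentzian metric on $\R^d$, constant outside a compact set. Fourier multipliers
act on $u$ after subtraction of this constant. For $w$ continuous, compactly
supported and in $W^{1,3}$, set
\begin{multline}\label{eq:N}
 \N(w,u)=\int M(u)\p u\cdot(\p w\otimes Au)+\tfrac12\Com(wM(u);\p u,\p u)\\
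 +\tfrac12\int wM'(u)[Au]\,\p u\cdot\p u .
\end{multline}
Let $J_\eps$ be the convolution with an even nonnegative mollifier, and
$A_\eps=J_\eps AJ_\eps$. For a measure $F$, the notation $F(wAu)$ stands for
$\lim_{\eps\to0}F(wA_\eps u)$ when this limit exists.

\begin{lemma}\label{lem:noether}
If $\E(u,\cdot)$ is equal to a measure $F$ near $\supp w$, then $\N(w,u)=F(wAu)$.
\end{lemma}

\begin{proof}
By density we may take $\phi=wA_\eps u$ in \eqref{eq:weak}. As $A_\eps u\to Au$ in
$L^3$, only the term $\int Wy\cdot A_\eps y$, with $W=wM(u)$ and $y=\p u$, needs
attention. It is equal to
\[
 \tfrac12\Com(W;J_\eps y,J_\eps y)+\int[J_\eps,W]y\cdot AJ_\eps y .
\]
The first term converges by \eqref{eq:calderon}. The second one is bounded by
$C\|\p W\|_3\|y\|_3\,\eps\|\p J_\eps y\|_3$, which tends to $0$ for $y\in L^3$.
\end{proof}

\section{Defect measures and the limit Einstein equation}\label{sec:defect}

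\subsection{Local representatives}
Fix $x_0\in\M$ and a chart at $x_0$. Let $\zeta$ be a smooth cutoff with small
support, with values in $[0,1]$, equal to $1$ near the closure of a ball $\Omega$
centered at $x_0$. Set
\[
 u_n=g(x_0)+\zeta(g_n-g(x_0)),\qquad u=g(x_0)+\zeta(g-g(x_0)),
\]
and
\[
 h_n=u_n-u,\qquad v_n=|D|h_n .
\]
For large $n$, $u_n$ and $u$ are Lorentzian on $\R^d$, and they agree with $g_n$
and $g$ in $\Omega$. The sequences $\p h_n$, $v_n$ and $Ah_n$ are oscillating. From
now on the symbols of Section~\ref{sec:tools} are evaluated at $g(x)$. With
$T_n=T_{g_n}(f_n)$, the Einstein equations read, in $\Omega$,
\begin{equation}\label{eq:Fn}
 \E(u_n,\cdot)=F_n,\qquad F_n=2T_n-2\Lambda|g_n|^{1/2}g_n^{-1}dx .
\end{equation}
Take $\phi=\chi\,\tau\otimes\tau$ with $\tau$ a timelike covector and $\chi\geq0$.
Then $\E(g_n,\phi)$ is bounded, and $\phi(\xi^\sharp,\xi^\sharp)\geq c\chi$ on
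$\supp f_n$, with $c>0$. Hence $f_n$ is locally bounded. We extract a subsequence
such that $f_n\rightharpoonup f$. Then $T_n\rightharpoonup T=T_g(f)$, and we call
$F$ the weak limit of $F_n$.

\begin{lemma}\label{lem:loc}
For $\chi\in\Con_c(\Omega)$ one has $\chi R(x,D/|D|)v_n=o(1)$, with the
coefficients of $R$ placed on the left.
\end{lemma}

\begin{proof}
We may take $\chi$ smooth. Set $Y_n=\chi(M(u_n)\p u_n-M(u)\p u)$, so that
$Y_n=\chi M(u)\p h_n+o(1)$. By \eqref{eq:weak} and \eqref{eq:Fn}, $\dv Y_n$ is a
bounded sequence of measures. The sequence $Y_n'=|D|^{-1}\dv Y_n$ is oscillating,
and $\|(1-\psi(\eps|D|))Y_n'\|_{L^1}\leq C\eps$. By interpolation, $Y_n'=o(1)$. On
the other hand $Y_n'=-\chi E(x,D/|D|)v_n+o(1)$ by Proposition~\ref{prop:tri}(4).
We conclude with \eqref{eq:E}, since $\q$ is nondegenerate.
\end{proof}

\subsection{The microlocal defect measure: proof of Proposition~\ref{prop:limit}}
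By \cite{Gerard,Tartar}, along a subsequence there is a nonnegative Hermitian
matrix of measures $\nu$ on $\Omega\times\Sp$ such that
\begin{equation}\label{eq:nu}
 \int\chi\,\big(b(D)v_n^I\big)\big(b'(D)v_n^J\big)\,dx\to
 \int\chi(x)\,b(\theta)\,b'(-\theta)\,d\nu^{IJ},\qquad\chi\in\Con_c(\Omega).
\end{equation}
Here $I$ and $J$ label the components in $\Sym$. The projection of $\tr\nu$ on
$\Omega$ is the weak limit of $|\p h_n|^2$, so it is a bounded function. By density,
\eqref{eq:nu} holds for $\chi\in L^3$ with compact support in $\Omega$. Since $v_n$
is real, the map $\theta\mapsto-\theta$ sends $\nu$ to its transpose. For a bilinear
symbol $\beta$ we write $\beta:\nu=\sum\beta_{IJ}\nu^{IJ}$, and we set
\begin{equation}\label{eq:mu}
 \mu=\tfrac14\,Q:\nu .
\end{equation}
Lemma~\ref{lem:loc} gives $R\nu=0$. Hence $\beta:\nu=0$ if $\beta\equiv0$. By
Lemma~\ref{lem:alg}(3), $\mu$ is nonnegative, and
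\[
 \mu=\tfrac14\mathbf 1_{\{p=0\}}|g|^{1/2}\,\q:\nu .
\]
The measure $\mu$ is also even in $\theta$. Now $\nu$ is the $H^1$-microlocal defect
measure of the tensor $g_n-g$. As a functional on symbols of order two it does not
depend on the coordinates \cite{Gerard}. After a diagonal extraction, the measures
\eqref{eq:mu} thus define a kinetic measure on $\M$.

Letting $n\to\infty$ in \eqref{eq:Fn} gives, for $\phi\in\Con_c^\infty(\Omega)$,
\begin{equation}\label{eq:limeq}
 \E(u,\phi)=F(\phi)-\tfrac12\lim_n\int M'(u)[\phi]\,\p h_n\cdot\p h_n .
\end{equation}
The last limit is $\int\delta_\phi E:d\nu$, where $\delta_\phi$ is the derivative
with respect to $g$ in the direction $\phi$. Since
$\delta_\phi p=-\phi(\theta^\sharp,\theta^\sharp)$, Lemma~\ref{lem:alg}(2) shows that
it is equal to $-4T_g(\mu)(\phi)$. With \eqref{eq:weak} this proves
Proposition~\ref{prop:limit}. \qed

\subsection{The trilinear defect}
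Let $\mathcal S$ be the space of smooth functions on $\X$ with values in trilinear
forms on $\Sym\otimes\mathbb C$. A permutation acts on $\mathcal S$ by permuting
frequencies and arguments together. For $x\in\Omega$, let $\I_x\subset\mathcal S$ be
the set of sums of symbols in which some argument $h_j$ appears through
$R(x,\hat\xi_j)h_j$. Thus $m\in\I_x$ means $m\equiv0$.

\begin{proposition}\label{prop:theta}
Along a further subsequence there are linear forms $\Theta_x$ on $\mathcal S$,
defined for almost every $x\in\Omega$, such that
\begin{equation}\label{eq:theta}
 I_m(\chi v_n,v_n,v_n)\to\int\chi(x)\Theta_x(m)\,dx,\qquad
 \chi\in\Con_c(\Omega),\ m\in\mathcal S .
\end{equation}
For almost every $x$, the form $\Theta_x$ is continuous for $\|\cdot\|_*$, is
invariant under permutations, and vanishes on $\I_x$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:tri}(1) and separability, we may assume that all the limits
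in \eqref{eq:theta} exist, and that $|v_n|^3\rightharpoonup\varsigma$ in $L^2$. For
real $\chi$, Proposition~\ref{prop:tri}(4) allows one to put a factor $\chi^{1/3}$ in
each argument. The limit is thus bounded by $\|m\|_*\int|\chi|\varsigma$, and it has
a density $\Theta_x(m)$ with $|\Theta_x(m)|\leq\varsigma(x)\|m\|_*$. We choose these
densities linearly on a countable dense rational subspace of $\mathcal S$, and extend
by continuity. Invariance under permutations follows from
Proposition~\ref{prop:tri}(4).

Write $R(x,\hat\xi)$ as a finite sum of continuous functions of $x$ times functions
of $\hat\xi$. By the same proposition,
\[
 \int\chi(x)\,\Theta_x\big(m(R(x,\hat\xi_1)\cdot,\cdot,\cdot)\big)dx
 =\lim_nI_m\big(\chi R(x,D/|D|)v_n,v_n,v_n\big),
\]
which is zero by Lemma~\ref{lem:loc}. We let $m$ range over a countable dense set and
use the invariance under permutations.
\end{proof}

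\section{Interaction with matter: proof of Theorem~\ref{th:closure}}\label{sec:matter}

Let $\Psi\in\Con_c^\infty(\Omega\times\Sp)$. The Vlasov equation for $f_n$, applied
to $|\xi|\Psi(x,\hat\xi)$, gives
\begin{equation}\label{eq:ineq}
 \Big|\int\la\theta,\p_x\Psi\ra_{g_n}\,df_n\Big|
 \leq C\int\big(|\Psi|+|\nabla_\theta\Psi|\big)df_n,
\end{equation}
with $C$ independent of $n$.

We choose an open set $\V=-\V\subset\Sp$. Under (H2), take $\V=\Sp$. Under (H1), we
use that a null covector is never orthogonal to a timelike one. After shrinking
$\Omega$, there are open sets $\V$ and $\mathcal K$ in $\Sp$, and $c>0$, with the
following properties for large $n$. The null directions of $g$ over $\overline\Omega$
lie in $\V$. The directions of $\supp f_n$ over $\Omega$ lie in a fixed compact subset
of $\mathcal K$. Finally,
\begin{equation}\label{eq:nonres}
 |\la\omega,\theta\ra_{g_n(x)}|\geq c,\qquad
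 x\in\Omega,\ \omega\in\V,\ \theta\in\mathcal K .
\end{equation}
A symbol $a$ as in Section~\ref{sec:tools} is called \emph{admissible} if $a|_\Sp$ is
supported in $\V$.

\begin{proposition}\label{prop:work}
Assume {\rm(H1)} or {\rm(H2)}, and let $a$ be admissible.
\begin{enumerate}
\item If $\chi\in\Con_c^\infty(\Omega)$, then $F_n(\chi Au_n)\to F(\chi Au)$.
\item If $w_n\to0$ in $\Con^{1/2}$, with supports in a fixed compact subset of
$\Omega$, then $F_n(w_nAu_n)\to0$.
\end{enumerate}
\end{proposition}

The cosmological term in $F_n$ converges uniformly, and $Au_n\rightharpoonup Au$ in
$L^2$. We may thus replace $F_n$ and $F$ by $T_n$ and $T$.

\subsection{Bounded speeds: proof of Proposition~\ref{prop:work} under (H1)}
The following averaging lemma uses nothing on the density beyond its total mass.

\begin{lemma}\label{lem:avg}
Assume {\rm(H1)}, and let $b\in\Con_c^\infty(\V)$. For $w$ supported in a fixed
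compact subset of $\Omega$, for $\Phi\in L^\infty(\R^d;\Sym)$ and $k\geq1$, one has
\[
 |T_n(w\,b(D)P_k\Phi)|\leq C2^{-k/4}\|w\|_{\Con^{1/2}}\|\Phi\|_\infty,
\]
uniformly for large $n$. The same estimate holds for $T$.
\end{lemma}

\begin{proof}
We absorb the factors $g_n^{-1}$ of $T_n$ in $w$. We then have to estimate
$\int w\,\vartheta(\theta)\,b(D)P_k\Phi\,df_n$, with $w$ and $\Phi$ scalar of norm
one and $\vartheta\in\Con_c^\infty(\mathcal K)$. We may assume that $k$ is large. Let
$(\zeta_y)$ be a nonnegative partition of unity with bounded overlap, with $\zeta_y$
supported within $2^{-k/2}$ of the point $y$ and $|\p\zeta_y|\leq C2^{k/2}$. For the
points $y$ with $w(y)\neq0$, set
\[
 \Psi_y(\cdot,\theta)=\frac{\vartheta(\theta)\,b(D)P_k}{i\la D,\theta\ra_{g_n(y)}}\,\Phi .
\]
By \eqref{eq:nonres} this multiplier has a Schwartz kernel at scale $2^{-k}$, and
\[
 |\Psi_y|+|\nabla_\theta\Psi_y|\leq C2^{-k},\qquad|\p_x\Psi_y|\leq C .
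\]
Moreover $\la\theta,\p_x\Psi_y\ra_{g_n(y)}=\vartheta\,b(D)P_k\Phi$. Let
$\Psi=\sum_yw(y)\zeta_y\Psi_y$. On $\supp\zeta_y$ one has $g_n-g_n(y)=O(2^{-k/2})$ and
$w-w(y)=O(2^{-k/4})$, while $\Psi_y\p\zeta_y=O(2^{-k/2})$. Hence
\[
 \la\theta,\p_x\Psi\ra_{g_n}=w\,\vartheta\,b(D)P_k\Phi+O(2^{-k/4})
\]
uniformly. The estimate follows from \eqref{eq:ineq}. It passes to the weak limit $T$.
\end{proof}

We write
\[
 A=A\psi(|D|)+\sum_{k\geq1}\sum_jb_j(D)P_k\p_j,
\]
where the $b_j$ are supported in $\V$. We apply the lemma with
$\Phi=J_\eps^2\p_ju_n$. The resulting series for $T_n(wA_\eps u_n)$ is dominated by
$C\|w\|_{\Con^{1/2}}\sum_k2^{-k/4}$, uniformly in $\eps$ and $n$. It follows that
$T_n(wAu_n)$ exists, is the sum of the series with $\eps=0$, and is
$O(\|w\|_{\Con^{1/2}})$. This is (2). The same expansion holds for $T(\chi Au)$. Each
term of the series for $T_n(\chi Au_n)$ converges to the corresponding term for
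$T(\chi Au)$, because $T_n\rightharpoonup T$ and $u_n\to u$ uniformly. Dominated
convergence gives (1). \qed

\subsection{Densities in $L^q$: proof of Proposition~\ref{prop:work} under (H2)}
Particles may now travel with the waves, and \eqref{eq:nonres} is lost. The next lemma
says that the only component of the metric felt by a particle vanishes at the
resonances. We prove it in Section~\ref{sec:force}.

\begin{lemma}\label{lem:force}
Assume {\rm(H2)}. For $b\in\Con^\infty(\Sp\times\Sp)$ and $\chi\in\Con_c(\Omega)$,
\[
 \int\chi(x)\big(b(D,\theta)v_n\big)(x)(\theta^\sharp,\theta^\sharp)\,df_n(x,\theta)\to0 .
\]
\end{lemma}

Under (H2), $T_n$ converges weakly in $L^q$, and $Au_n$ is bounded in $L^{q'}$. This
gives (2), and also $T_n(\chi Au)\to T(\chi Au)$. Since $g_n\to g$ uniformly,
Lemma~\ref{lem:force} with $b(\omega,\theta)=ia(\omega)$ gives $T_n(\chi Ah_n)\to0$.
This proves (1). \qed

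\begin{proof}[Proof of Theorem~\ref{th:closure}]
The measure $f$ is supported in $\{p\leq0\}$ and has a density in $L^q_{\rm loc}$. By
density it suffices to prove \eqref{eq:vlasov} for a product $\chi(x)a(\xi)$, with
$\chi\in\Con_c^\infty(\Omega)$ and $a$ of degree one and of any parity. Let $p_n$ be
the symbol associated with $g_n$. At almost every $x$,
\[
 H_{p_n}(\chi a)=H_p(\chi a)+\chi\sum_j\p_{\xi_j}a\,(\p_jh_n)(\theta^\sharp,\theta^\sharp)+r_n,
\]
with $r_n\to0$ uniformly. The integral of the left-hand side against $f_n$ is zero.
The integral of the sum tends to $0$ by Lemma~\ref{lem:force}, applied with
$b=i\omega\cdot\p_\xi a(\theta)$. Finally, $H_p(\chi a)$ is a finite sum of bounded
functions of $x$ times continuous functions of $\theta$, and the velocity averages of
$f_n$ converge weakly in $L^q$. Hence $\int H_p(\chi a)\,df=0$. The last statement of
the theorem follows from Proposition~\ref{prop:limit} and Theorem~\ref{th:transport},
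whose proof does not use the present one.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:force}}\label{sec:force}
Consider symbols $\beta(x,\omega,\theta)$ with values in linear forms on $\Sym$. They
are taken continuous in $(x,\theta)$ with values in $\Con^\infty(\Sp_\omega)$, and
compactly supported in $x\in\Omega$. Set
\[
 S_n(\beta)=\int\big(\beta(x,D,\theta)v_n\big)(x)\,df_n(x,\theta).
\]
An expansion in spherical harmonics in $\omega$ and H\"older's inequality give
$|S_n(\beta)|\leq C\sup_{x,\theta}\|\beta\|_{\Con^N(\Sp_\omega)}$. We say that $\beta$
is negligible if $S_n(\beta)\to0$. The following symbols are negligible:
\begin{itemize}
\item[(a)] $\beta\circ R(x,\omega)$, for any $\beta$;
\item[(b)] $\la\omega,\theta\ra\,\beta$, for any $\beta$;
\item[(c)] any symbol supported in $\{p(x,\theta)>0\}$.
\end{itemize}
Indeed, in case (c) one has $S_n(\beta)=0$ for large $n$. For (a) and (b) it suffices,
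by density, to take $\beta=\chi(x)\vartheta(\theta)b(\omega)\lambda$, with smooth factors
and $\lambda$ a linear form. Then (a) follows from Lemma~\ref{lem:loc} and
Proposition~\ref{prop:tri}(4). For (b), use \eqref{eq:ineq} with
$\Psi=\chi\vartheta\,b(D)\lambda(h_n)$. This is allowed by (H2), since $b(D)h_n$ lies in
$W^{1,r}$ for all $1<r<\infty$. The right-hand side tends to $0$ because
$b(D)h_n=o(1)$, and the left-hand side is $|S_n(\la\omega,\theta\ra\beta)|$ up to a term
that tends to $0$.

With $\Pi$, $K^+$ and $B$ taken at the frequency $\omega$, one has
\begin{align*}
 h(\theta^\sharp,\theta^\sharp)&=(\Pi h)(\theta^\sharp,\theta^\sharp)
   +2\la\omega,\theta\ra\la K^+h,\theta\ra,\\
 (\Pi h)(\omega^\sharp,\omega^\sharp)&=\la\omega,B\Pi h\ra+\tfrac12p(\omega)\tr\Pi h .
\end{align*}
By Lemma~\ref{lem:alg}(1) the second line is of type (a). The symbol in
Lemma~\ref{lem:force} may thus be replaced by
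\[
 \beta_0(h)=\chi\,b\,\big((\Pi h)(\theta^\sharp,\theta^\sharp)
 -(\Pi h)(\omega^\sharp,\omega^\sharp)\big),
\]
which vanishes for $\omega=\pm\theta$. Let
$\kappa(\omega,\theta)=\sum_e\tilde\kappa_e(\omega)\kappa_e(\theta)$, with the cutoffs of
Section~\ref{sec:tri}. It is equal to $1$ near $\omega=\pm\theta$.

Consider a point with $\omega\neq\pm\theta$. If $p(x,\theta)\leq0$ and
$\la\omega,\theta\ra=0$, then $\omega$ is spacelike, and near this point
$\Pi=p(\omega)^{-1}\Pi R$. In a neighborhood of any such point, therefore, $\beta_0$ is
of one of the types (a), (b), (c). By a partition of unity, $(1-\kappa)\beta_0$ is
negligible.

It remains to estimate $\kappa\beta_0$. The dependence of $\beta_0$ on $x$ is through
finitely many bounded factors, so we may assume that it is a smooth function of
$(\omega,\theta)$ that vanishes for $\omega=\pm\theta$, and integrate over $\supp\chi$.
For $\theta\in\supp\kappa_e$, the symbol $(\tilde\kappa_e\beta_0(\cdot,\theta))\circ L_e$
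is $O(\delta)$ in $\Con^N(\Sp)$. Indeed, on its support $L_e\omega/|L_e\omega|$ is within
$C\delta$ of $\pm\theta$, and its derivatives in $\omega$ are $O(\delta)$. We expand this
symbol in spherical harmonics and undo the linear change of variables. The function
\[
 G_e=\sup_{\theta\in\supp\kappa_e}|\tilde\kappa_e(D)\beta_0(D,\theta)v_n|
\]
then satisfies $\|G_e\|_r\leq C_r\delta$. Consequently
\[
 \Big\|\sup_\theta|(\kappa\beta_0)(D,\theta)v_n|\Big\|_r
 \leq\big\|\max_eG_e\big\|_r\leq C_r\delta^{1-(d-1)/r}.
\]
With $r\geq\max(q',2d)$ we obtain $|S_n(\kappa\beta_0)|\leq C\delta^{1/2}$, uniformly in
$n$. Since $\delta$ is arbitrary, the lemma follows. \qed

\section{Propagation of the backreaction: proof of Theorem~\ref{th:transport}}
\label{sec:transport}

We assume (H1) or (H2). For an admissible $a$, set
\[
 m_a(x)=\frac{a(\xi_1)+a(\xi_2)+a(\xi_3)}{|\xi_1||\xi_2||\xi_3|}\;V .
\]
This symbol is invariant under permutations. It is smooth on $\X$, because near $\F_1$
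both $\sum_ja(\xi_j)/|\xi_1|$ and $V/(|\xi_2||\xi_3|)$ are smooth. Being odd and
homogeneous, $a$ is linear on each line through the origin. Hence
\begin{equation}\label{eq:collinear}
 m_a=0\quad\text{on }\Z .
\end{equation}
The theorem rests on the two following propositions.

\begin{proposition}\label{prop:identity}
For $\chi\in\Con_c^\infty(\Omega)$ and $a$ admissible,
\[
 2\int H_p(\chi a)\,d\mu=\frac i6\int\chi(x)\,\Theta_x(m_a(x))\,dx .
\]
\end{proposition}

\begin{proposition}\label{prop:cubic}
For $a$ admissible, $\Theta_x(m_a(x))=0$ for almost every $x\in\Omega$.
\end{proposition}

Together they give $\int H_p(\chi a)\,d\mu=0$ for admissible $a$. The same follows for
any odd $a$: multiplication by an even cutoff, supported in $\V$ and equal to $1$ near
the null directions, does not change the integral. If $a$ is even, then $H_p(\chi a)$ is
odd, and the integral vanishes since $\mu$ is even. Sums of products $\chi(x)a(\xi)$ are
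dense in the $\Con^1$ topology, and Theorem~\ref{th:transport} follows.

\subsection{The commutator identity: proof of Proposition~\ref{prop:identity}}
In this computation $M$ and $M'$ are evaluated at $u$, and $\sim$ means that the
difference tends to $0$. Lemma~\ref{lem:noether} applies to $u_n$ by \eqref{eq:Fn}, and
to $u$ by \eqref{eq:limeq}. With Proposition~\ref{prop:work}(1) we obtain
\begin{equation}\label{eq:diff}
 \N(\chi,u_n)-\N(\chi,u)\sim\tfrac12\int\chi M'[Au]\,\p h_n\cdot\p h_n .
\end{equation}
We now expand the left-hand side from \eqref{eq:N}. Set $W_n=\chi(M(u_n)-M(u))$. Then
$\p W_n=\chi M'[\p h_n]+o(1)$, and Proposition~\ref{prop:tri}(4) gives
\[
 AW_n=\chi M'[Ah_n]+o(1),\qquad|D|W_n=\chi M'[v_n]+o(1).
\]
Terms with exactly one oscillating factor tend to $0$. The contributions of the three
terms of \eqref{eq:N} to $\N(\chi,u_n)-\N(\chi,u)$ are therefore
\begin{gather*}
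 \int M\p h_n\cdot(\p\chi\otimes Ah_n),\\
 \tfrac12\Com(\chi M;\p h_n,\p h_n)+\Com(W_n;\p u,\p h_n)
   +\tfrac12\Com(W_n;\p h_n,\p h_n),\\
 \tfrac12\int\chi M'[Au]\,\p h_n\cdot\p h_n+\int\chi M'[Ah_n]\,\p u\cdot\p h_n
   +\tfrac12\int\chi M'[Ah_n]\,\p h_n\cdot\p h_n .
\end{gather*}
The middle terms of the last two lines cancel in the limit, by Lemma~\ref{lem:com}(2).
The first term of the last line is the right-hand side of \eqref{eq:diff}. We are left
with $Z_n+Z_n'\to0$, where
\begin{align*}
 Z_n&=\int M\p h_n\cdot(\p\chi\otimes Ah_n)+\tfrac12\Com(\chi M;\p h_n,\p h_n),\\
 Z_n'&=\tfrac12\Com(W_n;\p h_n,\p h_n)+\tfrac12\int\chi M'[Ah_n]\,\p h_n\cdot\p h_n .
\end{align*}

By \eqref{eq:nu}, the first term of $Z_n$ converges to the integral against $\nu$ of the
form $(h,h')\mapsto a(\theta)M(\theta\otimes h)\cdot(\p\chi\otimes h')$. This form is even
in $\theta$, so only its symmetric part $\frac12a\,\p\chi\cdot\p_\xi E$ contributes. By
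Lemma~\ref{lem:com}(1), the second term converges to
$-\frac12\int\p_\xi a\cdot\p_x(\chi E):d\nu$. Using $E:\nu=0$ and
Lemma~\ref{lem:alg}(2), we get
\begin{align*}
 \lim Z_n&=\tfrac12\int\big(\p_\xi E\cdot\p_x(\chi a)-\p_xE\cdot\p_\xi(\chi a)\big):d\nu\\
 &=\tfrac12\int H_p(\chi a)\,Q:d\nu=2\int H_p(\chi a)\,d\mu .
\end{align*}
Here $\p_xE$ is defined for almost every $x$, which suffices since $\nu$ has a bounded
density.

Up to terms that tend to $0$, $Z_n'$ is a trilinear form in $v_n$ with the symbol
\[
 -\frac i2\,\chi\,\frac{a(\xi_1)+a(\xi_2)+a(\xi_3)}{|\xi_1||\xi_2||\xi_3|}\,
 M'[h_1](\xi_2\otimes h_2)\cdot(\xi_3\otimes h_3).
\]
Its average over permutations is $-\frac i6\chi m_a$. We conclude with
Proposition~\ref{prop:theta}. \qed

\subsection{Waves of different frequencies}
The faces of $\X$ describe a short wave travelling through a much longer one. They
require one more relation, which expresses the conservation of the energy of the short
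wave at the scale of the long one. Let $c(\omega,\theta)$ be smooth with values in linear
forms on $\Sym$, odd in $\theta$, and supported in $\Sp\times\V$. Set
\[
 n_c=\frac{|\xi_3|\,c(\hat\xi_1,\hat\xi_3)(h_1)\,E(\xi_2)(h_2,h_3)
 +|\xi_2|\,c(\hat\xi_1,\hat\xi_2)(h_1)\,E(\xi_3)(h_2,h_3)}{|\xi_1||\xi_2||\xi_3|}.
\]
Near $\F_2$ and $\F_3$ each of the two terms is smooth and congruent to $0$. In the
coordinates \eqref{eq:coord} the numerator vanishes at $s=0$, since $c$ is odd in
$\theta$. Hence $n_c\in\mathcal S$. A Taylor expansion in $s$ and
Lemma~\ref{lem:alg}(2) give
\begin{equation}\label{eq:nface}
 n_c|_{\F_1}\equiv c(h_1)\;\omega\cdot\p_\xi E(\theta)(h_2,h_3)
 \equiv2\la\omega,\theta\ra\,c(h_1)\,Q(\theta)(h_2,h_3).
\end{equation}

\begin{lemma}\label{lem:cons}
For almost every $x\in\Omega$, one has $\Theta_x(n_c)=0$ for all such $c$.
\end{lemma}

\begin{proof}
The map $c\mapsto n_c$ is continuous. By an expansion in $\omega$ and separability, it
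suffices to treat one symbol $c=b(\omega)a(\theta)\lambda$, with $a$ admissible and
$\lambda$ a linear form. Let $\chi\in\Con_c^\infty(\Omega)$ and
$w_n=\chi\,b(D)\lambda(h_n)$. This sequence is bounded in $W^{1,r}$ and tends to $0$ in
$L^r$ for all $1<r<\infty$, so it tends to $0$ in $\Con^{1/2}$. By
Lemma~\ref{lem:noether} and Proposition~\ref{prop:work}(2), $\N(w_n,u_n)\to0$.

The last term of \eqref{eq:N} tends to $0$. With $W_n=w_nM(u_n)$ and $M=M(u)$, one has
\[
 \p w_n=\chi b(D)\lambda(\p h_n)+o(1),\qquad\p W_n=M\p w_n+o(1),
\]
and so $AW_n=MAw_n+o(1)$. We substitute $u_n=u+h_n$ in the first two terms of
\eqref{eq:N}. By Lemma~\ref{lem:com}(2), the terms with two oscillating factors add up,
in the limit, to
\[
 \int M\p h_n\cdot(\p w_n\otimes Au)
 +\int M\p u\cdot\big(\p w_n\otimes Ah_n-(Aw_n)\p h_n\big).
\]
The first integral tends to $0$ by \eqref{eq:nu}, since $E\nu=0$. The second one tends to
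$0$ as well: by \eqref{eq:nu}, $\p_jw_n\,Ah_n$ and $Aw_n\,\p_jh_n$ have the same weak
limit, both having the symbol $\chi\,b(\theta)\theta_ja(\theta)$. Hence
\[
 \int M\p h_n\cdot(\p w_n\otimes Ah_n)+\tfrac12\Com(W_n;\p h_n,\p h_n)\to0 .
\]
As a trilinear form in $v_n$, this has the symbol
$-i\chi\,b(\hat\xi_1)\lambda(h_1)/(|\xi_1||\xi_2||\xi_3|)$ times
\[
 a(\xi_3)M(\xi_2\otimes h_2)\cdot(\xi_1\otimes h_3)
 +\tfrac12\big(a(\xi_2)+a(\xi_3)\big)M(\xi_2\otimes h_2)\cdot(\xi_3\otimes h_3).
\]
We average over the exchange of the indices $2$ and $3$, and use $\xi_1+\xi_3=-\xi_2$ and
$\xi_1+\xi_2=-\xi_3$. The symbol becomes $\frac i2\chi n_c$. Thus
$\int\chi\,\Theta_x(n_c)\,dx=0$ for all $\chi$.
\end{proof}

\subsection{The cubic term: proof of Proposition~\ref{prop:cubic}}
Fix $x$ at which the conclusions of Proposition~\ref{prop:theta} and
Lemma~\ref{lem:cons} hold. By \eqref{eq:collinear} and Proposition~\ref{prop:tri}(3),
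$\Theta_x(\kappa^\delta m_a)\to0$ as $\delta\to0$. It therefore suffices to prove that
$\Theta_x(m)=0$ for $m=(1-\kappa^\delta)m_a$, with $\delta$ fixed.

\emph{The interior.} Three null covectors with zero sum are pairwise orthogonal, hence
collinear. At each interior point of $\supp m$, one of the $\xi_j$ is thus not null. By
Lemma~\ref{lem:alg}(4), $\kappa m\in\I_x$ for every smooth $\kappa$ compactly supported
in the interior of $\X$. The same is true of $\kappa n_c$, by \eqref{eq:E}.

\emph{The faces.} On $\F_1$ one has
\[
 \sum_j\frac{a(\xi_j)}{|\xi_1|}=a(\omega)-\omega\cdot\p_\xi a(\theta),\qquad
 \frac V{|\xi_2||\xi_3|}=-\delta_{h_1}E(\theta)(h_2,h_3).
\]
With Lemma~\ref{lem:alg}(2) this gives
\[
 m|_{\F_1}\equiv\gamma(\omega,\theta)\,h_1(\theta^\sharp,\theta^\sharp)\,Q(\theta)(h_2,h_3),
\]
where $\gamma$ is smooth, even in $\theta$, and zero near $\omega=\pm\theta$. We claim that
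\begin{equation}\label{eq:division}
 \gamma\,h_1(\theta^\sharp,\theta^\sharp)
 =2\la\omega,\theta\ra\,c(h_1)+p(\theta)\,c'(h_1)+c''(R(\omega)h_1),
\end{equation}
with $c,c',c''$ smooth and $c$ supported in $\Sp\times\V$. By a partition of unity it is
enough to check this near each point of $\supp\gamma$. If $p(\theta)\neq0$, we divide by
$p(\theta)$. If $p(\theta)=0$, then $\theta\in\V$, and we divide by $\la\omega,\theta\ra$
when it is not zero. In the remaining case $\omega$ is orthogonal to the null covector
$\theta$ and not parallel to it, so that $p(\omega)>0$. Then, with $R$ and $B$ taken at
$\omega$,
\[
 p(\omega)\,h_1(\theta^\sharp,\theta^\sharp)
 =(Rh_1)(\theta^\sharp,\theta^\sharp)+2\la\omega,\theta\ra\la Bh_1,\theta\ra .
\]
This proves the claim. Taking the even part of \eqref{eq:division} in $\theta$, we may
assume that $c$ is odd in $\theta$. Since $pQ\equiv0$, a comparison with \eqref{eq:nface}
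gives $m\equiv n_c$ on $\F_1$.

\emph{Conclusion.} Let $n$ be the sum of $n_c$ and of its two images under cyclic
permutations. Then $\Theta_x(n)=0$. Since $m$ is invariant under permutations and
$n_c\equiv0$ on $\F_2\cup\F_3$, one has $m-n\equiv0$ on each face. We extend the
coefficients of these congruences to $\X$. This gives $m'\in\I_x$ such that $m-n-m'$
vanishes on $\p\X$. By Proposition~\ref{prop:tri}(2), this symbol is a limit in
$\|\cdot\|_*$ of its products with interior cutoffs, and these products lie in $\I_x$.
Hence $\Theta_x(m-n-m')=0$, and so $\Theta_x(m)=0$. \qed

\subsection{Support propagation: proof of Corollary~\ref{cor:nogen}}
We use the following result, \cite[Theorem~1.10]{BDLR}. It also follows from the
superposition principle \cite{AC}.

\begin{theorem}[Burq--Dehman--Le Rousseau]\label{th:BDLR}
Let $X$ be a continuous vector field on a smooth manifold. Let $\tilde\mu$ be a
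nonnegative Radon measure such that $\int Xb\,d\tilde\mu=0$ for all $b\in\Con_c^\infty$.
Then $\supp\tilde\mu$ is a union of maximal integral curves of $X$.
\end{theorem}

Let $g$ be $\Con^1$. For $b\in\Con_c(T^*\M\setminus0)$, set
\[
 \int b\,d\tilde\mu=\int\Big(\int_0^\infty b(x,s\xi)\,s^{-3}ds\Big)d\mu .
\]
The support of $\tilde\mu$ is the cone over $\supp\mu$. If $b$ is smooth, then
\[
 \int_0^\infty(H_pb)(x,s\xi)\,s^{-3}ds=H_p\int_0^\infty b(x,s\xi)\,s^{-2}ds,
\]
and the last integral is homogeneous of degree one. By Theorem~\ref{th:transport},
$\int H_pb\,d\tilde\mu=0$. By Theorem~\ref{th:BDLR}, each point of $\supp\tilde\mu$ lies
on a maximal null bicharacteristic contained in $\supp\tilde\mu$. This curve passes over
$\mathcal O$. But $\mu$ vanishes over $\mathcal O$, as one sees by testing $T_g(\mu)$
against $\chi\,\tau\otimes\tau$ with $\tau$ timelike. Hence $\mu=0$.

For the second item, take $a=\xi(Y)$ in \eqref{eq:vlasov}, with $Y$ a smooth compactly
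supported vector field. Then $H_pa=(\mathscr L_Yg)(\xi^\sharp,\xi^\sharp)$, so $T_g(\mu)$
is divergence free. We conclude with Proposition~\ref{prop:limit} and the Bianchi
identity. \qed

\section{Lack of closure: proof of Theorem~\ref{th:disks}}\label{sec:disks}

We use counter-rotating disks, which go back to Morgan and Morgan \cite{MM}. We stack
them periodically and give them a rapidly oscillating density.

\subsection{Stacks of disks}
Let $\M=\R_t\times(2,3)_\rho\times(\R/2\pi\mathbb Z)_\vartheta\times\R_z$. The Weyl metric
\begin{equation}\label{eq:weyl}
 -e^{2U}dt^2+e^{2(\gamma-U)}(d\rho^2+dz^2)+\rho^2e^{-2U}d\vartheta^2,
\end{equation}
with $U$ and $\gamma$ functions of $(\rho,z)$, is Ricci flat where
\begin{equation}\label{eq:weyleq}
 U_{\rho\rho}+\rho^{-1}U_\rho+U_{zz}=0,\qquad
 \gamma_\rho=\rho(U_\rho^2-U_z^2),\qquad\gamma_z=2\rho U_\rho U_z .
\end{equation}
The first equation is the integrability condition for the other two. Suppose that $U$
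solves it on the slab $0\leq z\leq1/n$, is smooth up to the boundary, and is even about
$z=1/(2n)$. Then $\gamma$ is also even about this plane. We extend both functions with
period $1/n$ in $z$. The resulting metric $g_n$ is Lipschitz, and it is even across each
plane $z\in\mathbb Z/n$. On these planes, $U_z$ and $\gamma_z$ denote the limits from
above, and we set $\beta=\rho U_\rho$.

By the junction formula of Israel \cite{Israel,GeTr}, $G(g_n)$ is carried by the planes.
Its surface density is $S^i_j=\delta^i_j[\tr\mathrm{II}]-[\mathrm{II}^i_j]$, where
$\mathrm{II}$ is one half of the normal derivative of the induced metric and the brackets
denote jumps. From above, the eigenvalues of $\mathrm{II}$ in the directions
$t,\rho,\vartheta$ are $e^{U-\gamma}$ times $U_z$, $\gamma_z-U_z$ and $-U_z$. Since
$\gamma_z=2\beta U_z$, we find
\[
 S^t_t=-4e^{U-\gamma}U_z(1-\beta),\qquad S^\rho_\rho=0,\qquad
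 S^\vartheta_\vartheta=4e^{U-\gamma}U_z\,\beta .
\]
Assume that $U_z\geq0$ and $0<\beta<1/2$ on the planes. Define the timelike covectors
\[
 \xi_\pm=-\sqrt{1-\beta}\,e^Udt\pm\sqrt\beta\,\rho e^{-U}d\vartheta
\]
and the kinetic measure
\begin{equation}\label{eq:fn}
 \int b\,df_n=\sum_{z\in\mathbb Z/n}\int2\rho U_z\,
 \big(b(x,\xi_+)+b(x,\xi_-)\big)\,dt\,d\rho\,d\vartheta .
\end{equation}
The volume element of the planes is $\rho e^{\gamma-U}dt\,d\rho\,d\vartheta$. Hence
$G(g_n)\,d\mathrm{vol}_{g_n}=T_{g_n}(f_n)$.

At the points $(x,\xi_\pm)$, the symbol $p_n$ of $g_n$ satisfies
\begin{equation}\label{eq:radial}
 \p_\rho p_n=2U_\rho(1-\beta)+2(U_\rho-\rho^{-1})\beta=2(U_\rho-\beta/\rho)=0 .
\end{equation}
Moreover $\p_zp_n=0$ there, since the averages of $\p_zg_n$ over small balls vanish by
symmetry. On $\supp f_n$, the field $H_{p_n}$ is thus a combination of $\p_t$ and
$\p_\vartheta$ whose coefficients do not depend on $(t,\vartheta)$. The measure
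\eqref{eq:fn} is invariant under translations in $(t,\vartheta)$, and \eqref{eq:vlasov}
follows. So $(g_n,f_n)$ solves the Einstein--Vlasov system.

\subsection{Choice of the potential}
Let $c=1/100$ and $k=n^3$. With $H_0^{(1)}$ the Hankel function, set
$Z_j(\rho)=(\pi jk/2)^{1/2}e^{i\pi/4}H_0^{(1)}(jk\rho)$. Uniformly for $j\geq1$ and
$2\leq\rho\leq3$, one has
\[
 Z_j=\rho^{-1/2}e^{ijk\rho}+O(k^{-1}),\qquad
 Z_j'=ijk\big(\rho^{-1/2}e^{ijk\rho}+O(k^{-1})\big).
\]
On the slab, with $z'=z-1/(2n)$, we take
\[
 U=c(\rho^2-2z'^2)-\frac{4c}n\sum_{j=1}^{n}\Big(1-\frac jn\Big)
 \frac{\cosh(jkz')}{jk\,\sinh(jk/(2n))}\operatorname{Re}Z_j(\rho).
\]
This function is even in $z'$ and solves the first equation of \eqref{eq:weyleq}. We
normalize $\gamma$ by $\gamma(2,1/(2n))=16c^2$.

The second term of $U$ tends to $0$ uniformly. Its gradient is $O(e^{-k\ell})$, where
$\ell$ is the distance to the planes, and $k/n\to\infty$. Hence $\nabla U$ and
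$\nabla\gamma$ are bounded, and they converge in every $L^r_{\rm loc}$, $r<\infty$, to the
gradients of $c\rho^2$ and $c^2\rho^4$. Thus \eqref{eq:hf} holds, and the limit $g$ is the
smooth metric \eqref{eq:weyl} with $U=c\rho^2$ and $\gamma=c^2\rho^4$. The convergence is
strong in $W^{1,r}_{\rm loc}$, so $\mu=0$.

Introduce the Fej\'er kernel and its conjugate,
\[
 K_n(y)=1+2\sum_{j=1}^n\Big(1-\frac jn\Big)\cos jy\geq0,\qquad
 \tilde K_n(y)=2\sum_{j=1}^n\Big(1-\frac jn\Big)\sin jy .
\]
On the planes one finds, uniformly in $\rho$,
\begin{align}
 U_z&=\frac{2c}n\Big(1-\rho^{-1/2}+\rho^{-1/2}K_n(k\rho)+O(n^{-2})\Big),\label{eq:Uz}\\
 \beta&=2c\rho^2+2c\rho^{1/2}\,\frac{\tilde K_n(k\rho)}n+o(1).\label{eq:beta}
\end{align}
For large $n$, it follows that $U_z\geq cK_n(k\rho)/n\geq0$. Since $|\tilde K_n|\leq n$, we
also have $0.04\leq\beta\leq0.22$. The construction above therefore applies, and (H1)
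holds.

\subsection{The limit distribution}
Let $f$ be a weak limit point of $(f_n)$. It is supported in $\{\xi_\rho=\xi_z=0\}$. Let
$p$ be the symbol of $g$, and take
\[
 a=\chi(x)\,\xi_\rho\,\frac{\p_\rho p}{|\xi|^2},\qquad
 0\leq\chi\in\Con_c^\infty(\M),\quad\chi\neq0 .
\]
On $\supp f$ one has $H_pa=-\chi(\p_\rho p)^2/|\xi|^2$. Hence, along the subsequence,
\begin{equation}\label{eq:defect}
 -\int H_pa\,df=\lim_n\int\chi\,\frac{(\p_\rho p)^2}{|\xi|^2}\,df_n .
\end{equation}
The computation \eqref{eq:radial}, now made with the limit metric, and \eqref{eq:beta} give
\[
 \p_\rho p(x,\xi_\pm)=2(2c\rho-\beta/\rho)+o(1)
 =-4c\rho^{-1/2}\,\frac{\tilde K_n(k\rho)}n+o(1).
\]
There are $n$ planes per unit length in $z$, the mass of $f_n$ is locally bounded, and
$k\to\infty$. By \eqref{eq:fn} and \eqref{eq:Uz}, the right-hand side of \eqref{eq:defect}
is therefore at least a positive constant times
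\[
 \liminf_n\int_0^{2\pi}K_n(y)\Big(\frac{\tilde K_n(y)}n\Big)^2dy .
\]
For $1/(2n)\leq y\leq1/n$ one has
\[
 K_n(y)=\frac{\sin^2(ny/2)}{n\sin^2(y/2)}\geq\frac{4n}{\pi^2},\qquad
 \tilde K_n(y)\geq\frac{4y}\pi\sum_{j=1}^nj\Big(1-\frac jn\Big)\geq\frac{n^2-1}{3\pi n}.
\]
The lower limit is thus positive, and $\int H_pa\,df<0$. The measure $f$ does not solve the
Vlasov equation for $g$. \qed

\end{document}
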